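\documentclass[leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\pt}{\partial}
\newcommand{\ep}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem*{assumption}{Assumption}
\numberwithin{equation}{section}

\title{Non-uniqueness of plane Leray--Hopf flows on a time dependent domain and the sharp H\"older exponent for uniqueness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the uniqueness theorem for the two-dimensional Navier--Stokes equations fails on continuously moving domains. We construct a disc with one obstacle, whose motion is H\"older continuous with every exponent below $1/2$, in which a small smooth initial velocity generates infinitely many Leray--Hopf solutions. The force and the boundary velocity are zero. The exponent is sharp: for obstacles of arbitrary shape which stay apart, uniqueness holds for every exponent above $1/2$. If the motion is Lipschitz, uniqueness persists through arbitrary collisions of boundedly many obstacles, but it can fail for countably many.
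\end{abstract}

\section{Introduction}
Let $\Omega(t)\subset\R^2$, $0\le t\le T$, be bounded open sets which vary continuously with $t$. We consider the problem
\begin{equation}\tag{N-S}
\begin{cases}
\pt_tu-\Delta u+u\cdot\nabla u+\nabla p=\Div G,\quad \Div u=0&\text{in }\Omega(t),\\
u=w&\text{on }\pt\Omega(t),\\
u(\cdot,0)=a&\text{in }\Omega(0).
\end{cases}
\end{equation}
When the domain is fixed, Ladyzhenskaya \cite{La} and Lions and Prodi \cite{LP} proved that weak solutions in the energy class are unique. No regularity of the boundary is needed for this. Our question is whether their theorem survives when the domain moves.

The variational theory on noncylindrical domains goes back to Lions \cite{L57}, and for (N-S) to Fujita and Sauer \cite{FS}. Existence is known in great generality. Indeed, Neustupa \cite{N} constructed weakly continuous solutions with the energy inequality in continuously varying three-dimensional domains of arbitrary shape. See also Saari and Schwarzacher \cite{SS} for the pressure in H\"older domains. On the other hand, the known uniqueness theorems require a regular motion, and usually proceed by a transformation to a cylinder; see Inoue and Wakimoto \cite{IW}, Miyakawa and Teramoto \cite{MT} and, for the Stokes system, Burman, Frei and Massing \cite{BFM}. Rougher motions have been treated for equations without a divergence constraint by Brown, Hu and Lieberman \cite{BHL} and B\"ogelein, Duzaar, Scheven and Singer \cite{BDSS}, and topological transitions by Olshanskii and Reusken \cite{OR}. To the best of our knowledge, it has remained open whether uniqueness holds for every continuous motion, even for the linear Stokes system.

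We answer this question in the negative, and we find the H\"older exponent at which uniqueness is restored. The known examples of non-uniqueness are of a different nature. Those on the two-dimensional torus \cite{CL,X} lie outside the energy class. That of Albritton, Bru\'e and Colombo \cite{ABC} is three-dimensional and forced. That of Starovoitov \cite{St} concerns the unknown trajectory of a free body after a collision. In our example the domain is prescribed, and two of the solutions satisfy the energy equality at all times but one.

Let us describe the mechanism. A thin wall which is present for a very short time acts on the velocity almost as an orthogonal projection. A long product of slowly varying projections can turn a vector with little loss of norm. This is the principle of the quantum Zeno effect \cite{MS,AV}, and of the divergent products of projections in \cite{KP}. We observe that circular walls transport a radial vortex in this way along two one-parameter groups of M\"obius maps. These groups generate the dilations. Hence a vortex can be shrunk to a point in finite time while it keeps most of its energy. It can also be expanded again from that point, and the equations do not determine its amplitude.

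For uniqueness, the difficulty is that a mollification in time destroys the boundary condition, and no change of variables is available. We compare the solution at two times, using only test fields which do not depend on time. To build them we must remove the harmonic part of the Helmholtz--Weyl decomposition which passes through gaps that are about to close. As in Foia\c{s} and Temam \cite{FT} and, for moving domains, Kanno, Okabe and Ushikoshi \cite{KOU}, we handle this part through the fluxes across cross-sections, without estimating the harmonic fields themselves.

The results are stated in Section 2. Section 3 contains the approximation of solenoidal fields. In Section 4 we prove the energy equality and uniqueness, and in Section 5 we construct the counterexamples.

\section{Main results}
\subsection{Notations and setting}
\subsubsection{Assumption on the domain}
We write $B(x,r)$ for an open disc and $B_r=B(0,r)$. We put $K(t)=\R^2\setminus\Omega(t)$ and $d(x,t)=\dist(x,K(t))$.

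\begin{assumption}
There are $R,\Lambda>0$ and $0<\alpha\le1$ such that $\Omega(t)\subset B_R$ and
\begin{equation}\label{holder}
|d(x,t)-d(x,s)|\le\Lambda|t-s|^\alpha\quad\text{for }x\in\R^2,\ s,t\in[0,T].
\end{equation}
\end{assumption}

Thus $K(t)$ is $\alpha$-H\"older continuous in the Hausdorff distance, and $Q=\{(x,t)\,;\,x\in\Omega(t)\}$ is relatively open in $\R^2\times[0,T]$. The sets $\Omega(t)$ need not be connected or regular. We shall refer to the following conditions, in which $N$ and $d_0>0$ do not depend on $t$.
\begin{itemize}
\item[(A)] $K(t)$ has at most $N$ connected components, and $\alpha=1$.
\item[(B)] Distinct components of $K(t)$ have distance at least $d_0$, and $\alpha>1/2$.
\item[(C)] Distinct components of $K(t)$ have distance at least $d_0$, each has diameter at least $d_0$, and $\alpha=1/2$.
\end{itemize}
In (B) and (C) the number of components is also bounded, by some $N=N(R,d_0)$.

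\subsubsection{Notations}
The norm and inner product of $L^2(\R^2)$ are $\|\cdot\|$ and $(\cdot,\cdot)$, and $\nabla^\perp=(-\pt_2,\pt_1)$. For an open set $\Omega$, let $C^\infty_{0,\sigma}(\Omega)$ be the space of smooth solenoidal fields with compact support in $\Omega$, and let $L^2_\sigma(\Omega)$ be its closure in $L^2$. We put
\begin{gather*}
V(\Omega)=\{v\in H^1_0(\Omega)^2\,;\,\Div v=0\},\\
\mathcal V=\{v\in L^2(0,T;H^1(\R^2))\,;\,v(t)\in V(\Omega(t))\text{ for a.e. }t\}.
\end{gather*}
Fields in these spaces are extended by zero. For an interval $I$, let $X(I)=L^\infty(I;L^2(\R^2))\cap L^2(I;H^1(\R^2))$, with the norm $\|v\|_{X(I)}=\|v\|_{L^\infty L^2}+\|\nabla v\|_{L^2L^2}$. Ladyzhenskaya's inequality gives
\begin{equation}\label{lady}
\|v\|_{L^4(\R^2\times I)}\le C\|v\|_{X(I)}
\end{equation}
with an absolute constant.

\subsubsection{Formulation of problem}
A \emph{test field} is a smooth solenoidal field $\varphi$ on $\R^2\times[0,T]$ with compact support in $Q$ and $\varphi(T)=0$. For $F\in L^2(\R^2\times(0,T))$, we say that $v$ \emph{solves $\pt_tv=\Div F$ with datum $a$} if
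\begin{equation}\label{weak}
\int_0^T\bigl\{-(v,\pt_t\varphi)+(F,\nabla\varphi)\bigr\}\,dt=(a,\varphi(0))\quad\text{for all test fields }\varphi.
\end{equation}

\begin{definition}[Weak solution]
Let $a\in L^2(\R^2)$, $G\in L^2(\R^2\times(0,T))$, and let $w\in X(0,T)$ satisfy $\Div w=0$ in $Q$. A \emph{weak solution} of (N-S) is a field $u\in X(0,T)$ with $u-w\in\mathcal V$ which solves
\[
\pt_tu=\Div(\nabla u-u\otimes u+G)
\]
with datum $a$. For the Stokes system we omit $u\otimes u$. When $w=0$ and $G=0$, we put
\[
\mathcal E(t)=\|u(t)\|^2+2\int_0^t\|\nabla u\|^2\,ds.
\]
We then call $u$ a \emph{Leray--Hopf solution} if it is weakly continuous in $L^2(\R^2)$, $u(0)=a$, and $\mathcal E(t)\le\mathcal E(s)$ for $s=0$ and a.e. $s>0$, and all $t\ge s$.
\end{definition}

\subsection{Non-uniqueness of Leray--Hopf solutions}
\begin{theorem}\label{thm:non}
There exist $0<t_*<T$ and two families of the form $\Omega(t)=B_1\setminus O(t)$, with compact sets $O(t)\subset B_{1/2}$, such that, respectively,
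\begin{itemize}
\item[(I)] each $O(t)$ is a point, a circular arc or a circle, and \eqref{holder} holds for every $\alpha<1/2$, with $\Lambda=\Lambda(\alpha)$;
\item[(II)] each $O(t)$ is the union of a fixed countable set and finitely many circular arcs, and \eqref{holder} holds with $\alpha=\Lambda=1$.
\end{itemize}
For each family the following assertions hold with $w=0$ and $G=0$.
\begin{itemize}
\item[(i)] The Stokes system has a nonzero weak solution with datum $0$.
\item[(ii)] There is $b\in C^\infty_{0,\sigma}(B_1)$ such that, for all small $\kappa>0$, (N-S) has a continuum of Leray--Hopf solutions with datum $a=\kappa b$. They coincide on $[0,t_*]$ and are strongly continuous in $L^2$ at every $t\ne t_*$. Two of them satisfy $\mathcal E(t)=\|a\|^2$ for all $t\neq t_*$.
\end{itemize}
\end{theorem}

\begin{remark}
The obstacles have zero area, so the fluid never enters a region where its initial velocity was left unspecified. The arcs are walls at rest which are extended and retracted at their ends. They are not transported material bodies.
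\end{remark}

\subsection{Existence and uniqueness of weak solutions}
\begin{theorem}\label{thm:uni}
Let $\{\Omega(t)\}$ satisfy the Assumption and one of (A), (B), (C).
\begin{itemize}
\item[(i)] For any data $a,G,w$, (N-S) has at most one weak solution.
\item[(ii)] Suppose that $w$ solves $\pt_tw=\Div F_w$ with datum $w_0$ for some $F_w\in L^2$, and that $a-w_0\in L^2_\sigma(\Omega(0))$. Then a weak solution exists, and $u-w\in C([0,T];L^2(\R^2))$. If $w=0$, $w_0=0$ and $G=0$, then $\mathcal E(t)=\|a\|^2$ for all $t$.
\end{itemize}
The same holds for the Stokes system.
\end{theorem}

\begin{remark}
\begin{itemize}
\item[(a)] The family (I) satisfies (B) except for the value of $\alpha$. Hence $1/2$ is the critical exponent for obstacles which stay apart. The family (II) shows that the bound on the number of components in (A) cannot be dropped.
\item[(b)] Condition (A) covers finitely many rigid bodies of arbitrary shape which move with prescribed bounded velocities in a finitely connected container. The set of contact times is not restricted.
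\item[(c)] We do not decide the case of collisions with $1/2\le\alpha<1$, nor the endpoint $\alpha=1/2$ in (B).
\end{itemize}
\end{remark}

\section{Preliminaries}
In this section $K\supset\R^2\setminus B_R$ is a closed set with at most $N$ components, $\Omega=\R^2\setminus K$ and $d=\dist(\cdot,K)$. This is the class of domains studied by \v{S}ver\'ak \cite{Sv}. Our aim is a quantitative form of the density of $C^\infty_{0,\sigma}(\Omega)$ in $V(\Omega)$.

Every $v\in V(\Omega)$ equals $\nabla^\perp\psi$ for a continuous $\psi\in H^2_{\rm loc}(\R^2)$. With the Hardy--Littlewood maximal operator $\mathcal M$ we put $m=(\mathcal M|\nabla v|^{3/2})^{2/3}$, so that $\|m\|\le C\|\nabla v\|$.

\subsection{The stream function near the boundary}
We start with a pointwise Hardy inequality in the manner of Haj\l asz \cite{H}.

\begin{lemma}\label{lem:hardy}
\begin{itemize}
\item[(i)] Let $\Gamma$ be a component of $K$, $z\in\Gamma$, $0<r\le60\diam\Gamma$ and $B=B(z,2r)$. Then $\osc_B\psi\le Cr\|\nabla v\|_{L^2(B)}$. At every Lebesgue point $x$ of $v$ with $|x-z|\le r$,
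\[
\osc_B\psi\le Cr^2m(x),\qquad|v(x)|\le Crm(x).
\]
\item[(ii)] $\psi$ is constant on each component of $K$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Each circle about $z$ of radius less than $r/120$ meets $\Gamma$. Integrating along these circles we obtain
\[
\int_{B(z,r/120)}|v|^{3/2}\le Cr^{3/2}\int_B|\nabla v|^{3/2},
\]
first for $v\in C_0^\infty(\Omega)^2$ and then for $v\in H^1_0(\Omega)^2$. By the Poincar\'e inequality the small disc may be replaced by $B$. The embedding $W^{2,3/2}(B)\subset C(\overline B)$ now yields
\[
\frac{\osc_B\psi}{r^2}+\frac{|v_B|}{r}\le C\Bigl(\frac1{|B|}\int_B|\nabla v|^{3/2}\Bigr)^{2/3},
\]
where $v_B$ is the mean of $v$. Since $|v(x)-v_B|\le Cr\mathcal M|\nabla v|(x)$, (i) follows.

(ii) We may suppose $\diam\Gamma>0$. For small $r$, cover $\Gamma\cap\overline{B_R}$ by at most $C(R/r)^2$ discs of radius $2r$, centered on $\Gamma$ and with bounded overlap. By (i) and the Schwarz inequality, $\psi(\Gamma)$ has measure at most $CR\|\nabla v\|_{L^2(\{d\le2r\})}$. This tends to zero with $r$, because $\nabla v=0$ a.e. on $K$. Since $\psi(\Gamma)$ is an interval, it is a point.
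\end{proof}

The differences of the constants in (ii) are the fluxes of $v$ across curves joining two components.

\subsection{Approximation of solenoidal fields}
\begin{lemma}\label{lem:thick}
Let $0<\delta\le1$, and let every component of $K$ have diameter at least $\delta$. For $v\in V(\Omega)$ there is $\phi\in V(\Omega)$, vanishing on $\{d\le20\delta\}$, such that
\[
\|\nabla\phi\|\le C\|\nabla v\|,\qquad\|v-\phi\|^2\le C\delta\|\nabla v\|^2,
\]
where $C=C(R,N)$. If distinct components are more than $60\delta$ apart, then $\delta$ may be replaced by $\delta^2$ in the last estimate.
\end{lemma}

\begin{proof}
\emph{Step 1: removal of the flux through narrow gaps.} Suppose that $\psi$ takes different values on two components at distance at most $60\delta$. Between these values choose two consecutive elements $c<c+J$ of the finite set $\psi(K)$. Put $K_+=K\cap\{\psi>c\}$ and $K_-=K\cap\{\psi\le c\}$. These sets are closed, and $0<h:=\dist(K_+,K_-)\le60\delta$. Lemma \ref{lem:hardy} with $r=h$ gives
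\begin{equation}\label{J}
J\le Ch\|\nabla v\|.
\end{equation}
Let $r(x)=\dist(x,K_+)+\dist(x,K_-)\ge h$. We claim that
\begin{equation}\label{r4}
J^2\int_\Omega r(x)^{-4}\,dx\le C\|\nabla v\|^2.
\end{equation}
Fix a point $z_\Gamma$ in each component $\Gamma$. Given $x$, let $z\in\Gamma$ be a nearest point of $K_+$. The disc $B(z,2r(x))$ meets $K_-$. If $\diam\Gamma\ge r(x)$, Lemma \ref{lem:hardy} gives $Jr(x)^{-2}\le Cm(x)$. Otherwise $r(x)\ge\max\{h,|x-z_\Gamma|/2\}$. Hence the left side of \eqref{r4} is at most $C\|m\|^2+CNJ^2h^{-2}$, and the claim follows from \eqref{J}.

Let $\rho_\pm$ be the regularized distances to $K_\pm$ \cite[Ch.~VI]{Ste}. Put $H=\chi(\rho_-/(\rho_++\rho_-))$, where $\chi$ is smooth, $\chi=0$ on $[0,1/3]$ and $\chi=1$ on $[2/3,1]$. Then $H=1$ near $K_+$, $H=0$ near $K_-$, and $|\nabla^jH|\le Cr^{-j}$ for $j=1,2$. In particular $\nabla^\perp H\in C^\infty_{0,\sigma}(\Omega)$. By \eqref{J} and \eqref{r4}, we have $J\|\nabla^2H\|\le C\|\nabla v\|$ and
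\[
J^2\|\nabla H\|^2\le CJ|\Omega|^{1/2}\Bigl(J^2\int_\Omega r^{-4}\Bigr)^{1/2}\le C\delta\|\nabla v\|^2.
\]
We replace $\psi$ by $\psi-JH$, which takes one value fewer on $K$. After at most $N-1$ such replacements, components with different values are more than $60\delta$ apart.

\emph{Step 2: cut-off.} For $d(x)<30\delta$, let $c(x)$ be the value of $\psi$ at a nearest point of $K$. By Step 1 this function is well defined and locally constant. Take $\eta$ supported in $\{d<30\delta\}$, equal to $1$ near $\{d\le20\delta\}$, with $|\nabla^j\eta|\le C\delta^{-j}$. Lemma \ref{lem:hardy} with $r=30\delta$ gives $|\psi-c|\le C\delta^2m$ and $|\nabla\psi|\le C\delta m$ a.e. on the support of $\eta$. Therefore $\phi=\nabla^\perp(\psi-\eta(\psi-c))$ satisfies $\|\nabla\phi\|\le C\|\nabla v\|$ and $\|\phi-\nabla^\perp\psi\|\le C\delta\|\nabla v\|$. Under the last hypothesis of the lemma, Step 1 is not needed.
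\end{proof}

\begin{proposition}\label{prop:app}
Let one of (A), (B), (C) hold. There are $C,\tau_0>0$ with the following property. For $t\in[0,T]$ and $0<\tau\le\tau_0$, every $v\in V(\Omega(t))$ can be written as $v=\phi+e$, where $\phi\in H^1(\R^2)$ is solenoidal, has compact support in $\Omega(s)$ whenever $|s-t|\le\tau$, and
\begin{equation}\label{app}
\|\nabla\phi\|\le C\|\nabla v\|,\qquad\|e\|\le C\sqrt\tau\,\|\nabla v\|.
\end{equation}
In particular, $C^\infty_{0,\sigma}(\Omega(t))$ is dense in $V(\Omega(t))$.
\end{proposition}

\begin{proof}
Put $K=K(t)$ and $\delta=2\Lambda\tau^\alpha$. By \eqref{holder}, it suffices to make the field vanish on $\{d\le\delta\}$ by a bounded number of modifications $e'$, each satisfying
\begin{equation}\label{mod}
\|\nabla e'\|\le C\|\nabla v\|,\qquad\|e'\|^2\le C\delta^{1/\alpha}\|\nabla v\|^2.
\end{equation}
In case (C), Lemma \ref{lem:thick} does this for small $\delta$.

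In cases (A) and (B), fix $\sigma\in(1/(2\alpha),1)$. Let $K^*$ be the union of the components of diameter at least $\delta$, so that $v\in V(\R^2\setminus K^*)$. Every other component lies in a closed disc $\overline{B(x_0,\delta)}$ centered on it. We add these discs to $K^*$ one at a time, keeping the field in $V(\R^2\setminus K^*)$. In case (B) the components of $K^*$ remain at least $d_0-2\delta>60\delta$ apart. Thus, in both cases, each application of Lemma \ref{lem:thick} to $K^*$ satisfies \eqref{mod}.

To add a disc, we first apply that lemma and obtain a field $\nabla^\perp\psi$ vanishing within distance $20\delta$ of $K^*$. If $r=\dist(x_0,K^*)\le18\delta$, it vanishes on $B(x_0,2\delta)$ and nothing more is needed. Otherwise put
\[
\rho=\min\{r/2,\delta^\sigma\}\ge9\delta,\qquad\ell=\log(\rho/3\delta)\ge1.
\]
Since $r\le R$, we have $\log(r/\delta)\le C\ell$. Let $\bar\psi$ and $q$ be the means of $\psi$ and $\nabla\psi$ on $B(x_0,3\delta)$. The field $\nabla\psi$ vanishes on a disc of radius $3\delta$ whose center is at distance $r$ from $x_0$. The usual comparison of the means of an $H^1$ function on two discs gives
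\[
|q|^2\le C\log(r/\delta)\|\nabla^2\psi\|^2\le C\ell\|\nabla v\|^2.
\]
Take $\zeta$ supported in $B(x_0,\rho)$ and equal to $1$ on $B(x_0,3\delta)$, with $|\nabla^j\zeta|\le C\ell^{-1}|x-x_0|^{-j}$ for $j=1,2$. Take a standard cut-off $\eta$ supported in $B(x_0,3\delta)$ and equal to $1$ on $B(x_0,2\delta)$. We subtract from $\psi$ the functions
\[
\psi_1=\zeta\,q\cdot(x-x_0),\qquad\psi_2=\eta\bigl(\psi-\bar\psi-q\cdot(x-x_0)\bigr).
\]
The result is constant on $B(x_0,2\delta)$ and unchanged near $K^*$. We have $\|\nabla^2\psi_1\|^2\le C|q|^2/\ell$ and
\[
\|\nabla\psi_1\|^2\le C\rho^2|q|^2\le C\delta^{2\sigma}|\log\delta|\,\|\nabla v\|^2.
\]
The Poincar\'e inequality gives $\|\nabla^2\psi_2\|+\delta^{-1}\|\nabla\psi_2\|\le C\|\nabla v\|$. So \eqref{mod} holds.

After at most $N$ steps $K^*\supset K$, and one more application of Lemma \ref{lem:thick} yields $\phi$. Finally, $\phi\rightharpoonup v$ in $H^1$ as $\tau\to0$, and each $\phi$ can be mollified. This proves the density.
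\end{proof}

\section{Energy equality and uniqueness}
Throughout this section one of (A), (B), (C) holds.

\subsection{The energy identity}
\begin{proposition}\label{prop:energy}
Let $v\in\mathcal V$ solve $\pt_tv=\Div F$ with datum $a\in L^2_\sigma(\Omega(0))$. After a change on a null set of times, $v\in C([0,T];L^2)$, $v(0)=a$, $v(t)\in L^2_\sigma(\Omega(t))$ and
\begin{equation}\label{energy}
\|v(t)\|^2=\|a\|^2-2\int_0^t(F,\nabla v)\,ds\quad\text{for all }t\in[0,T].
\end{equation}
\end{proposition}

\begin{proof}
Put $E=\|v\|^2$, $g=\|\nabla v\|$ and $f=\|F\|$. Let $\mathcal L$ be the set of Lebesgue points $t$ of $v:(0,T)\to L^2$ with $v(t)\in V(\Omega(t))$. Let $s<t$ belong to $\mathcal L$, and let $\phi\in H^1$ be solenoidal with compact support in $\Omega(t')$ for all $t'\in[s,t]$. Since $Q$ is open, we may insert in \eqref{weak} a mollification of $\phi$ multiplied by a cut-off in time. This gives
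\begin{equation}\label{two}
(v(t)-v(s),\phi)=-\int_s^t(F,\nabla\phi)\,dt'.
\end{equation}
The same holds for $s=0$, with $a$ in place of $v(s)$.

\emph{Step 1: absolute continuity.} Let $s,t\in\mathcal L$ with $0<\tau=t-s\le\tau_0$. Put $z=v(t)-v(s)$ and $\gamma=g(s)+g(t)$. We decompose $v(s)$ and $v(t)$ by Proposition \ref{prop:app} and use \eqref{two}. It follows that
\[
|(z,v(t)\pm v(s))|\le C\gamma\int_s^tf+C\sqrt\tau\,\gamma\|z\|.
\]
The minus sign gives $\|z\|^2\le C(\gamma\int_s^tf+\tau\gamma^2)$. The plus sign then gives
\[
\frac{|E(s+\tau)-E(s)|}\tau\le C\Bigl(\gamma\,\frac1\tau\int_s^{s+\tau}f+\gamma^2\Bigr).
\]
As $\tau\to0$, the right side converges in $L^1_{\rm loc}(0,T)$ as a function of $s$. Hence $E$ agrees a.e. with an absolutely continuous function on $[0,T]$, again denoted by $E$, and
\begin{equation}\label{ac}
|E'|\le C(gf+g^2)\quad\text{a.e.}
\end{equation}
We remove from $\mathcal L$ the null set where $E\ne\|v\|^2$.

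\emph{Step 2: the derivative.} Let $\phi\in C^\infty_{0,\sigma}(\R^2)$. On the open set of times at which $\operatorname{supp}\phi\subset\Omega(t)$, Step 1 applies to $v-\phi$, and $(\|v-\phi\|^2)'=E'+2(F,\nabla\phi)$ by \eqref{two}. Thus \eqref{ac} gives, a.e. on that set,
\begin{equation}\label{der}
|E'+2(F,\nabla\phi)|\le C\bigl(f\|\nabla(v-\phi)\|+\|\nabla(v-\phi)\|^2\bigr).
\end{equation}
For each finite union $U$ of rational discs, choose a countable $H^1$-dense subset of $C^\infty_{0,\sigma}(U)$. For a.e. $t$, \eqref{der} holds for all the chosen fields supported in $\Omega(t)$. These are dense in $V(\Omega(t))$ by Proposition \ref{prop:app}. Letting $\phi\to v(t)$, we obtain $E'=-2(F,\nabla v)$.

\emph{Step 3: continuity.} Fix $t_0\in[0,T]$. By \eqref{two} and the boundedness of $E$, there is $a_0\in L^2_\sigma(\Omega(t_0))$ such that $(v(t),\phi)\to(a_0,\phi)$ for all $\phi\in L^2_\sigma(\Omega(t_0))$, as $t\to t_0$ in $\mathcal L$. If $t_0=0$, then $a_0=a$. Formula \eqref{two} extends to the endpoint $t_0$, with the value $a_0$.

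Since $g^2$ is integrable, there are $t_n\to t_0$ in $\mathcal L\setminus\{t_0\}$ with $|t_n-t_0|g(t_n)^2\to0$. Write $v(t_n)=\phi_n+e_n$ as in \eqref{app}, with $\tau=|t_n-t_0|$. Then
\[
E(t_n)=(v(t_n),e_n)+(a_0,\phi_n)-\int_{t_0}^{t_n}(F,\nabla\phi_n)=(a_0,v(t_n))+o(1).
\]
Hence $E(t_0)=\|a_0\|^2$, and so $\|v(t)-a_0\|\to0$ as $t\to t_0$ in $\mathcal L$. Since $t_0$ is arbitrary, $v|_{\mathcal L}$ extends continuously to $[0,T]$.
\end{proof}

By this continuity, solutions can be restricted to subintervals and joined at a common endpoint. If a fixed field $\phi$ belongs to $V(\Omega(t))$ for all $t$, the proposition also applies to $v-\phi$. Comparing with \eqref{energy}, we get
\begin{equation}\label{fixed}
(v(t)-a,\phi)=-\int_0^t(F,\nabla\phi)\,ds.
\end{equation}

\subsection{Proof of Theorem \ref{thm:uni}}
\begin{lemma}\label{lem:stokes}
For $a\in L^2_\sigma(\Omega(0))$ and $G\in L^2$, there is a unique $v\in\mathcal V$ which solves $\pt_tv=\Div(\nabla v+G)$ with datum $a$. With an absolute constant,
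\begin{equation}\label{lin}
\|v\|_{X(0,T)}\le C(\|a\|+\|G\|_{L^2L^2}).
\end{equation}
If $G=0$, the map $a\mapsto v(t)$ is a contraction in $L^2$. If moreover $a\in V(\Omega(t))$ for all $t$, then
\begin{equation}\label{short}
\|v(t)-a\|^2\le\frac t2\|\nabla a\|^2.
\end{equation}
\end{lemma}

\begin{proof}
The form $\int_0^T\{-(v,\pt_t\varphi)+(\nabla v,\nabla\varphi)\}\,dt$ is continuous in $v\in\mathcal V$ for each test field $\varphi$. For $v=\varphi$ it equals $\frac12\|\varphi(0)\|^2+\|\nabla\varphi\|^2_{L^2L^2}$. Existence therefore follows from Lions' version of the Lax--Milgram lemma \cite[Ch.~III]{L61}. Uniqueness, \eqref{lin} and the contraction property follow from \eqref{energy}. Finally, \eqref{energy} for $v-a$ gives $\|v(t)-a\|^2=-2\int_0^t(\nabla v,\nabla v-\nabla a)$, which implies \eqref{short}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:uni}]
The Stokes case follows from Lemma \ref{lem:stokes}. Let $u_1,u_2$ be weak solutions of (N-S). Then $v=u_1-u_2\in\mathcal V$ satisfies \eqref{weak} with datum $0$ and $F=\nabla v-u_1\otimes v-v\otimes u_2$, which is in $L^2$ by \eqref{lady}. By \eqref{energy} and the inequalities of Ladyzhenskaya and Young,
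\[
\frac d{dt}\|v\|^2\le C\bigl(\|u_1\|_{L^4}^4+\|u_2\|_{L^4}^4\bigr)\|v\|^2.
\]
Hence $v=0$.

For (ii), we seek $v=u-w\in\mathcal V$ with datum $a-w_0$ and
\[
F=\nabla v-(v+w)\otimes(v+w)+\nabla w+G-F_w.
\]
By \eqref{lin} and \eqref{lady}, the contraction principle in $L^4$ gives a solution on a short time interval. Since $(v\otimes v,\nabla v)=0$, \eqref{energy} and Gronwall's inequality bound $v$ in $X(0,T')$ on the maximal interval $[0,T')$. Then $F\in L^2$ up to $T'$, and $v(T')\in L^2_\sigma(\Omega(T'))$ exists by Proposition \ref{prop:energy}. The solution can be continued from there unless $T'=T$. The energy equality is \eqref{energy}.
\end{proof}

\section{Construction of non-unique solutions}
We identify $\R^2$ with $\mathbb C$ and write $z=re^{i\theta}$. Let $\mathcal H=L^2_\sigma(B_1)$, and let $\Pi$ be the orthogonal projection of $L^2(\R^2)^2$ onto $\mathcal H$.

A countable compact set $Z$ has zero capacity, so $H^1_0(U\setminus Z)=H^1_0(U)$ for every open set $U$. Applying this to fields and to stream functions, we have
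\begin{equation}\label{polar}
V(U\setminus Z)=V(U),\qquad L^2_\sigma(B_1\setminus Z)=\mathcal H.
\end{equation}

\subsection{The effect of one wall}
Let $\Gamma\subset B_1$ be a circle and $0<\delta\le\tau$. A \emph{$\Gamma$-cycle} is a family $B_1\setminus O(t)$, $0\le t\le\tau+3\delta$, which satisfies (A) with some constants, and in which
\begin{itemize}
\item $O(t)$ is finite for $t\le\delta$ and at the final time;
\item $O(t)\subset\Gamma$ for $t\ge\delta$, and $O(t)=\Gamma$ for $2\delta\le t\le2\delta+\tau$.
\end{itemize}
By Lemma \ref{lem:stokes} and \eqref{polar}, the Stokes flow over a cycle defines a contraction $S:\mathcal H\to\mathcal H$.

\begin{lemma}\label{lem:wall}
Let $y,y'\in L^2(\R^2)^2$, and let $y-y'$ be orthogonal to $V(B_1\setminus\Gamma)$. For every $\phi\in V(B_1\setminus\Gamma)$,
\[
\|S\Pi y-\Pi y'\|\le2\|y'-\phi\|+\sqrt{2\tau}\,\|\nabla\phi\|+\sqrt{\delta/\tau}\,\|y-y'\|.
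\]
\end{lemma}

\begin{proof}
By \eqref{polar}, $V(B_1\setminus\Gamma)\subset V(B_1\setminus O(t))$ for all $t$. Thus \eqref{short} gives $\|S\phi-\phi\|\le\sqrt{2\tau}\|\nabla\phi\|$, and the first two terms bound $\|S\Pi y'-\Pi y'\|$.

Let $v$ be the Stokes flow with datum $\Pi(y-y')$. By \eqref{fixed} and \eqref{energy},
\[
|(v(2\delta),\xi)|=\Bigl|\int_0^{2\delta}(\nabla v,\nabla\xi)\,dt\Bigr|\le\sqrt\delta\,\|y-y'\|\,\|\nabla\xi\|\quad\text{for }\xi\in V(B_1\setminus\Gamma).
\]
We have $v(2\delta+\tau)=e^{-\tau A}v(2\delta)$, where $A$ is the self-adjoint Stokes operator of the fixed set $B_1\setminus\Gamma$. Choose $\xi=e^{-\tau A}v(2\delta+\tau)$. The left side is then $\|v(2\delta+\tau)\|^2$, while $\|\nabla\xi\|\le\tau^{-1/2}\|v(2\delta+\tau)\|$. Hence $\|S\Pi(y-y')\|\le\sqrt{\delta/\tau}\,\|y-y'\|$.
\end{proof}

\subsection{Dilation of a vortex by projections}
We write $\langle\psi,\chi\rangle=(\nabla\psi,\nabla\chi)$. This form is invariant under M\"obius maps. For $1/2\le\rho\le1$ put
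\[
g_\rho=(2\pi)^{-1/2}\min\{r/\rho,\rho/r\}\cos\theta.
\]
Then $\|\nabla g_\rho\|=1$, and $-\Delta g_\rho$ is the measure on $\{r=\rho\}$ with density $(2/\pi)^{1/2}\rho^{-1}\cos\theta$. Consequently
\begin{equation}\label{g}
\begin{gathered}
\langle\psi,g_\rho\rangle=0\quad\text{if $\psi$ is constant on }\{r=\rho\},\\
\langle f(r)\cos\theta,g_\rho\rangle=\sqrt{2\pi}\,f(\rho).
\end{gathered}
\end{equation}
The next lemma is the estimate of DeVore and Temlyakov \cite{DT} for the pure greedy algorithm, applied to the functions $g_\rho$.

\begin{lemma}\label{lem:greedy}
Let $\chi_0=f(r)\cos\theta$, where $f$ is smooth and supported in $[1/2,1]$. There are radii $\rho_l\in[1/2,1]$ such that the functions $\chi_{l+1}=\chi_l-\langle\chi_l,g_{\rho_l}\rangle g_{\rho_l}$ vanish on $\{r=\rho_l\}$ and
\[
\|\nabla\chi_l\|\le C(l+1)^{-1/6},\qquad\chi_l=\int g_\rho\,d\nu_l(\rho).
\]
Here $\nu_l$ is a measure on $[1/2,1]$ of total variation at most $C(l+1)$, and $C=C(f)$.
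\end{lemma}

\begin{proof}
Write $-\Delta\chi_0=k(r)\cos\theta$. The representation for $l=0$ holds with $d\nu_0=(\pi/2)^{1/2}\rho k(\rho)\,d\rho$. Choose $\rho_l$ to maximize $|\langle\chi_l,g_\rho\rangle|$, and call the maximum $y_l$. Since $\langle\chi_{l+1},g_{\rho_l}\rangle=0$, the vanishing follows from \eqref{g}.

Put $e_l=\|\nabla\chi_l\|^2$ and $b_l=|\nu_0|+\sum_{i<l}y_i$. Then $|\nu_l|\le b_l\le C(l+1)$, and $e_l=\int\langle\chi_l,g_\rho\rangle\,d\nu_l\le b_ly_l$. Hence
\[
e_{l+1}=e_l-y_l^2\le e_l(1-y_l/b_l),\qquad b_{l+1}=b_l(1+y_l/b_l).
\]
So $e_lb_l$ is nonincreasing, and $x_l=e_l/b_l^2\le1$ satisfies $x_{l+1}\le x_l(1-x_l)$. Therefore $x_l\le1/(l+1)$, and $e_l^3=(e_lb_l)^2x_l\le b_0^6/(l+1)$.
\end{proof}

Fix a smooth radial function $\Psi$, constant for $r\le1/2$ and zero for $r\ge1$, with $\|\nabla\Psi\|=1$. Consider the groups
\[
U_s(z)=z+s,\qquad L_s(z)=\frac z{1+sz},\qquad s\in\R.
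\]
If $p=1+s_1s_2>0$, multiplication of the corresponding matrices shows that
\begin{equation}\label{comm}
L_{-s_2p}\circ U_{-s_1/p}\circ L_{s_2}\circ U_{s_1}(z)=p^{-2}z.
\end{equation}
For $\mu$ near $1$ we take $p=\mu^{-1/2}$ and $|s_1|=|s_2|=|p-1|^{1/2}$. Following the four factors in turn, we obtain a path of M\"obius maps $M$ from the identity to $z\mapsto\mu z$, whose matrices stay near the identity.

We fix $\lambda>1$ so close to $1$ that the following holds for $\mu=\lambda^{\pm1}$. The four parameters in \eqref{comm} have modulus at most $1$. Along both paths, the zero of $M$ lies in $B_{1/8}$, its pole lies outside $B_4$, and
\[
B_{1/4}\subset M^{-1}(B_{1/2})\subset M^{-1}(\overline{B_1})\subset B_2.
\]

\begin{proposition}\label{prop:chain}
Let $\mu=\lambda^{\pm1}$, let $1/\ep$ be a large integer, and put $n=4\ep^{-7}$. There are circles $\Gamma_j\subset B_2$ and fields $y_j,y_j'\in L^2(\R^2)^2$, $1\le j\le n$, with the following properties. The constants depend only on $\Psi$ and $\lambda$.
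\begin{itemize}
\item[(i)] $\|y_j-y_j'\|\le C$, and $y_j-y_j'$ is orthogonal to $V(B\setminus\Gamma_j)$ for every disc $B\supset B_2$.
\item[(ii)] With $y_0'=\nabla^\perp\Psi$ and $y_{n+1}=\nabla^\perp[\Psi(\mu\,\cdot)]$, we have $\sum_{j=0}^n\|y_{j+1}-y_j'\|\le C\ep$.
\item[(iii)] For $0<h<1/16$ there is $\phi_j\in V(B_{2/h}\setminus\Gamma_j)$ such that
\[
\|y_j'-\phi_j\|\le C\ep^{-6}h^{1/2},\qquad\|\nabla\phi_j\|\le C\ep^{-6}h^{-1}.
\]
\end{itemize}
\end{proposition}

\begin{proof}
Divide each factor of \eqref{comm} into $1/\ep$ equal parts. This gives maps $M_0=\mathrm{id},\dots,M_{4/\ep}=\mu\,\mathrm{id}$ with $M_i=W_i\circ M_{i-1}$, where $W_i=U_s$ or $L_s$ and $|s|\le\ep$. By Taylor's formula,
\begin{equation}\label{taylor}
\|\nabla(\Psi\circ W_i^{-1}-\Psi-s\chi_0)\|\le C\ep^2,
\end{equation}
where $\chi_0=-\Psi'(r)\cos\theta$ for $U_s$, and $\chi_0=r^2\Psi'(r)\cos\theta$ for $L_s$. In both cases Lemma \ref{lem:greedy} applies to $\chi_0$. We number the pairs $(i,l)$ with $1\le i\le4/\ep$ and $0\le l<\ep^{-6}$ lexicographically by $j$, and put
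\begin{gather*}
\Gamma_j=M_i^{-1}(\{r=\rho_l\}),\\
y_j=\nabla^\perp[(\Psi+s\chi_l)\circ M_i],\qquad y_j'=\nabla^\perp[(\Psi+s\chi_{l+1})\circ M_i].
\end{gather*}

(i) The field $y_j-y_j'$ is a bounded multiple of $\nabla^\perp(g_{\rho_l}\circ M_i)$. Every field in $V(B\setminus\Gamma_j)$ has a stream function which is constant on $\Gamma_j$. So (i) follows from \eqref{g} and M\"obius invariance.

(ii) We have $y_{j+1}=y_j'$ as long as $i$ does not change. There remain $4/\ep+1$ terms. Each is at most $C\ep^2$, by \eqref{taylor}, M\"obius invariance and the bound $\|\nabla\chi_l\|\le C\ep$ for $l=\ep^{-6}$.

(iii) Up to a constant factor, $g_\rho\circ M_i$ equals $\rho^{-1}\operatorname{Re}M_i$ inside a circle and $\rho\operatorname{Re}(1/M_i)$ outside it. By the choice of $\lambda$, its derivatives of order $k=1,2$ are bounded by $C(1+|x|)^{-1-k}$ off this circle, uniformly in $\rho$ and $i$. Let $\psi$ be the stream function of $y_j'$ which vanishes at infinity. The representation in Lemma \ref{lem:greedy} gives
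\begin{gather*}
(1+|x|)|\psi|+(1+|x|)^2|\nabla\psi|\le C\ep^{-6},\\
\|\nabla\psi(\cdot+\xi)-\nabla\psi\|\le C\ep^{-6}|\xi|^{1/2}\quad\text{for }|\xi|\le1.
\end{gather*}
Moreover, $\psi$ equals a constant $c$ on $\Gamma_j$.

Let $\psi_h$ be the mollification of $\psi$ at scale $h$. Let $\eta$ be a standard cut-off, equal to $1$ within distance $h$ of $\Gamma_j$ and to $0$ beyond distance $2h$. Let $\zeta\in C_0^\infty(B_{2/h})$ be a standard cut-off equal to $1$ on $B_{1/h}$. We put
\[
\phi_j=\nabla^\perp\bigl(\zeta\psi_h-\eta(\psi_h-c)\bigr).
\]
This field vanishes near $\Gamma_j$. The support of $\eta$ has area at most $Ch$, and there $|\psi_h-c|\le C\ep^{-6}h$. Hence the mollification and $\eta$ each produce an $L^2$ error at most $C\ep^{-6}h^{1/2}$, and $\zeta$ produces an error at most $C\ep^{-6}h$. Together with $\|\nabla^2\psi_h\|\le Ch^{-1}\|\nabla\psi\|$, the same bounds give the estimate of $\nabla\phi_j$.
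\end{proof}

\subsection{Construction of the domains}
Put $r_k=\lambda^{-k}$ and $b_k=\nabla^\perp[\Psi(\cdot/r_k)]$. Then $\|b_k\|=1$ and $b_k\rightharpoonup0$ in $L^2$. For $k\ge k_0$, with $k_0$ large, we choose
\[
\ep=k^{-2},\qquad h=\ep^{28},\qquad\tau=h^3r_k^2,\qquad\delta=h^4r_k^2.
\]
We take the circles and fields of Proposition \ref{prop:chain} with $\mu=\lambda$, and rescale them by $\Gamma\mapsto r_k\Gamma$ and $y\mapsto r_k^{-1}y(\cdot/r_k)$. This preserves $L^2$ norms. Since $2r_k/h<1$ for large $k$, the rescaled $\phi_j$ belong to $V(B_1\setminus\Gamma_j)$.

The $k$-th \emph{contracting stage} consists of a $\Gamma_1$-cycle, \dots, a $\Gamma_n$-cycle in succession, with these $\tau$ and $\delta$. By Lemma \ref{lem:wall}, the $j$-th cycle satisfies
\[
\|S_j\Pi y_j-\Pi y_j'\|\le C\ep^{-6}h^{1/2}=C\ep^8.
\]
All $S_j$ are contractions, so the errors add. By Proposition \ref{prop:chain} (ii), the Stokes flow $S_k^-$ over the whole stage satisfies the first of the estimates
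\begin{equation}\label{stage}
\|S_k^-b_k-b_{k+1}\|\le Ck^{-2},\qquad\|S_k^+b_{k+1}-b_k\|\le Ck^{-2}.
\end{equation}
The second holds for the $k$-th \emph{expanding stage}, which is defined in the same way with $\mu=\lambda^{-1}$ and with $r_{k+1}$ in place of $r_k$.

Each $k$-th stage lasts less than $r_k^2$. We can therefore place the contracting stages on intervals $[t_k^-,t_{k+1}^-]$ and the expanding stages on intervals $[t_{k+1}^+,t_k^+]$, where
\[
0=t_{k_0}^-<t_{k_0+1}^-<\cdots<t_*<\cdots<t_{k_0+1}^+<t_{k_0}^+=T,\qquad t_k^\pm\to t_*.
\]
It remains to specify the cycles.

\emph{Family (I).} Put $O(0)=O(t_*)=\{0\}$, and mark a point on each circle. In the first time $\delta$ of a cycle, the obstacle is a point which travels uniformly from its previous position to the marked point. In the next time $\delta$ it grows uniformly, as an arc, to the whole circle. After the time $\tau$ it shrinks back to the marked point in the same way.

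During a $k$-th stage the obstacle lies in $B_{Cr_k}$, and its speed in the Hausdorff distance is at most $Ck^{224}/r_k$. For $s,t$ in this stage we thus have
\[
|d(x,t)-d(x,s)|\le C\min\{r_k,\,k^{224}r_k^{-1}|t-s|\}\le Ck^{224\alpha}r_k^{1-2\alpha}|t-s|^\alpha.
\]
For $\alpha<1/2$ these constants are summable in $k$. Since $O(t)\to\{0\}$ as $t\to t_*$, \eqref{holder} follows on $[0,T]$.

\emph{Family (II).} On each circle mark finitely many equally spaced points, with arc spacing at most $\delta$. The cycle starts and ends with this finite set. The circle is closed, and later opened, by letting an arc grow or shrink between each marked point and the next, with speed at most $1$.

Let $Z$ consist of $0$ and the marked points of all cycles. It is countable and compact. We define $O(t)$ as the union of $Z$ and the obstacle of the current cycle, and $O(t_*)=Z$. Then \eqref{holder} holds with $\alpha=\Lambda=1$. By \eqref{polar}, adding $Z$ does not change the spaces $V(\Omega(t))$, and it only reduces the class of test fields. So a weak solution for a cycle is also a weak solution for this family during that cycle.

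For both families, a compact interval not containing $t_*$ meets only finitely many cycles. On such an interval we solve the Stokes system and (N-S) cycle by cycle, by Section 4. We write $S(t,s)$ for the resulting Stokes flow. The relations \eqref{energy} and \eqref{fixed}--\eqref{short} remain valid there, with the same absolute constants.

\subsection{Proof of Theorem \ref{thm:non}}
Let $\mathcal D=C^\infty_{0,\sigma}(B_1\setminus\{0\})$, which is dense in $\mathcal H$ by \eqref{polar}. Each $\phi\in\mathcal D$ belongs to $V(\Omega(t))$ for all $t$ near $t_*$. Hence, by \eqref{fixed}, each of the solutions considered below, being bounded in $X$ on one side of $t_*$, has a weak limit in $\mathcal H$ at $t_*$ from that side. The constants below are independent of $k_0$ and $\kappa$.

\emph{Step 1: concentration.} Put $b=b_{k_0}$. Let $u$ be the solution of (N-S) on $[0,t_*)$ with datum $\kappa b$. It satisfies $\mathcal E(t)=\kappa^2$. By \eqref{lin} and \eqref{lady}, $\|u(t)-\kappa S(t,0)b\|\le C\kappa^2$. With \eqref{stage} we obtain
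\[
\|u(t_k^-)-\kappa b_k\|\le C\kappa(\kappa+k_0^{-1})\le\kappa/4,
\]
once $k_0$ is fixed large and $\kappa$ is small. Let $u_*$ be the weak limit of $u(t)$ as $t\uparrow t_*$. Since $b_k\rightharpoonup0$, we have $\|u_*\|\le\kappa/4$. On the other hand, $\|u(t)\|$ decreases to a limit which is at least $3\kappa/4$. Thus
\begin{equation}\label{defect}
\beta_*^2:=\lim_{t\uparrow t_*}\|u(t)\|^2-\|u_*\|^2\in[\kappa^2/2,\kappa^2],\qquad\beta_*>0.
\end{equation}

\emph{Step 2: linear solutions after $t_*$.} We take three limits as $k\to\infty$. Each exists in $X(t',T)$ for every $t'>t_*$, and so solves the corresponding Stokes system on $(t_*,T]$.

Firstly, by \eqref{stage} and \eqref{lin}, $S(t,t_k^+)b_k$ converges to a field $v$ with
\[
\|v\|_{X(t_*,T)}\le C,\qquad\|v(t_k^+)-b_k\|\le C/k.
\]
Since $\|v(t)\|$ is monotone and $v$ has a weak limit at $t_*$, it follows that
\begin{equation}\label{v}
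\|v(t)\|\to1\quad\text{and}\quad v(t)\rightharpoonup0\quad\text{as }t\downarrow t_*.
\end{equation}

Secondly, by \eqref{short} and the density of $\mathcal D$,
\[
\sup_{k\,:\,t_k^+\le t}\|S(t,t_k^+)u_*-u_*\|\to0\quad\text{as }t\downarrow t_*.
\]
Hence $S(t,t_k^+)u_*$ converges to a field $y$ with $\|y\|_{X(t_*,T)}\le C\kappa$, and $y(t)\to u_*$ strongly as $t\downarrow t_*$.

Thirdly, let $G\in L^2$, and solve the Stokes system with force $\Div G$ and zero datum at $t_k^+$. By \eqref{lin} these solutions converge to a field $\mathcal TG$, linear in $G$, with
\begin{equation}\label{T}
\|\mathcal TG\|_{X(t_*,t)}\le C\|G\|_{L^2(\R^2\times(t_*,t))}\quad\text{for }t_*<t\le T.
\end{equation}

\emph{Step 3: nonlinear solutions after $t_*$.} Let $|\beta|\le\beta_*$. By \eqref{lady} and \eqref{defect}, $\|y+\beta v\|_{L^4}\le C\kappa$. For small $\kappa$, the contraction principle in $L^4(\R^2\times(t_*,T))$ and \eqref{T} give a solution of
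\[
u^\beta=y+\beta v-\mathcal T(u^\beta\otimes u^\beta).
\]
It belongs to $X(t_*,T)$, and it solves (N-S) with the energy equality on compact subintervals of $(t_*,T]$. By \eqref{T}, $u^\beta(t)-u_*-\beta v(t)\to0$ strongly as $t\downarrow t_*$. Therefore \eqref{v} gives
\begin{equation}\label{limits}
u^\beta(t)\rightharpoonup u_*,\quad\|u^\beta(t)\|^2\to\|u_*\|^2+\beta^2,\quad\|u^\beta(t)-u^{\beta'}(t)\|\to|\beta-\beta'|.
\end{equation}

\emph{Step 4: conclusion.} Extend $u^\beta$ by $u$ on $[0,t_*)$ and by $u_*$ at $t_*$. It belongs to $\mathcal V\cap X(0,T)$, is weakly continuous, and is strongly continuous except at $t_*$. Given a test field $\varphi$, we add the weak formulations on $[0,t_k^-]$ and on $[t_k^+,T]$. The boundary terms $(u^\beta(t_k^\pm),\varphi(t_k^\pm))$ enter with opposite signs, and both tend to $(u_*,\varphi(t_*))$. So $u^\beta$ is a weak solution on $[0,T]$ with datum $\kappa b$.

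By \eqref{defect} and \eqref{limits}, these solutions are pairwise distinct, and
\[
\mathcal E(t)=\begin{cases}
\kappa^2&\text{for }t<t_*,\\
\kappa^2-\beta_*^2&\text{for }t=t_*,\\
\kappa^2-\beta_*^2+\beta^2&\text{for }t>t_*.
\end{cases}
\]
Thus $\mathcal E(t)\le\mathcal E(s)$ whenever $t\ge s$ and $s\ne t_*$, and every $u^\beta$ is a Leray--Hopf solution. For $\beta=\pm\beta_*$ we have $\mathcal E(t)=\kappa^2$ for all $t\ne t_*$. This proves (ii).

Finally, by \eqref{v} and the same argument, $v$ extended by zero on $[0,t_*]$ is a nonzero weak solution of the Stokes system with datum $0$. This proves (i). \qed

\begin{thebibliography}{99}
\bibitem{AV} Y. Aharonov and M. Vardi, Meaning of an individual ``Feynman path'', Phys. Rev. D 21 (1980), 2235--2240.
\bibitem{ABC} D. Albritton, E. Bru\'e and M. Colombo, Non-uniqueness of Leray solutions of the forced Navier--Stokes equations, Ann. of Math. 196 (2022), 415--455.
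\bibitem{BDSS} V. B\"ogelein, F. Duzaar, C. Scheven and T. Singer, Existence of variational solutions in noncylindrical domains, SIAM J. Math. Anal. 50 (2018), 3007--3057.
\bibitem{BHL} R. M. Brown, W. Hu and G. M. Lieberman, Weak solutions of parabolic equations in non-cylindrical domains, Proc. Amer. Math. Soc. 125 (1997), 1785--1792.
\bibitem{BFM} E. Burman, S. Frei and A. Massing, Eulerian time-stepping schemes for the non-stationary Stokes equations on time-dependent domains, arXiv:1910.03054.
\bibitem{CL} A. Cheskidov and X. Luo, $L^2$-critical nonuniqueness for the 2D Navier--Stokes equations, Ann. PDE 9 (2023).
\bibitem{DT} R. A. DeVore and V. N. Temlyakov, Some remarks on greedy algorithms, Adv. Comput. Math. 5 (1996), 173--187.
\bibitem{FT} C. Foia\c{s} and R. Temam, Remarques sur les \'equations de Navier--Stokes stationnaires et les ph\'enom\`enes successifs de bifurcation, Ann. Scuola Norm. Sup. Pisa 5 (1978), 29--63.
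\bibitem{FS} H. Fujita and N. Sauer, On existence of weak solutions of the Navier--Stokes equations in regions with moving boundaries, J. Fac. Sci. Univ. Tokyo 17 (1970), 403--420.
\bibitem{H} P. Haj\l asz, Pointwise Hardy inequalities, Proc. Amer. Math. Soc. 127 (1999), 417--423.
\bibitem{IW} A. Inoue and M. Wakimoto, On existence of solutions of the Navier--Stokes equation in a time dependent domain, J. Fac. Sci. Univ. Tokyo 24 (1977), 303--319.
\bibitem{KOU} H. Kanno, T. Okabe and E. Ushikoshi, Helmholtz--Weyl decomposition on a time dependent domain for time periodic Navier--Stokes flows with large flux, arXiv preprint (2023).
\bibitem{KP} E. Kopeck\'a and A. Paszkiewicz, Strange products of projections, Israel J. Math. 219 (2017), 271--286.
\bibitem{La} O. A. Ladyzhenskaya, Solution ``in the large'' of the nonstationary boundary value problem for the Navier--Stokes system with two space variables, Comm. Pure Appl. Math. 12 (1959), 427--433.
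\bibitem{L57} J.-L. Lions, Sur les probl\`emes mixtes pour certains syst\`emes paraboliques dans les ouverts non cylindriques, Ann. Inst. Fourier 7 (1957), 143--182.
\bibitem{L61} J.-L. Lions, \'Equations diff\'erentielles op\'erationnelles et probl\`emes aux limites, Springer, 1961.
\bibitem{LP} J.-L. Lions and G. Prodi, Un th\'eor\`eme d'existence et unicit\'e dans les \'equations de Navier--Stokes en dimension 2, C. R. Acad. Sci. Paris 248 (1959), 3519--3521.
\bibitem{MS} B. Misra and E. C. G. Sudarshan, The Zeno's paradox in quantum theory, J. Math. Phys. 18 (1977), 756--763.
\bibitem{MT} T. Miyakawa and Y. Teramoto, Existence and periodicity of weak solutions of the Navier--Stokes equations in a time dependent domain, Hiroshima Math. J. 12 (1982), 513--528.
\bibitem{N} J. Neustupa, Existence of a weak solution to the Navier--Stokes equation in a general time-varying domain by the Rothe method, Math. Methods Appl. Sci. 32 (2009), 653--683.
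\bibitem{OR} M. Olshanskii and A. Reusken, Well-posedness of the heat equation in domains with topological transitions, arXiv:2603.05403.
\bibitem{SS} O. Saari and S. Schwarzacher, Construction of a right inverse for the divergence in non-cylindrical time dependent domains, arXiv:2107.09573.
\bibitem{St} V. N. Starovoitov, Nonuniqueness of a solution to the problem on motion of a rigid body in a viscous incompressible fluid, J. Math. Sci. 130 (2005), 4893--4898.
\bibitem{Ste} E. M. Stein, Singular Integrals and Differentiability Properties of Functions, Princeton Univ. Press, 1970.
\bibitem{Sv} V. \v{S}ver\'ak, On optimal shape design, J. Math. Pures Appl. 72 (1993), 537--551.
\bibitem{X} On uniqueness and non-uniqueness of weak solutions to the 2D Navier--Stokes equations with finite energy, arXiv:2612.35154.
\end{thebibliography}
\end{document}
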